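\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{discussion}[theorem]{Discussion}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\CM}{Cohen-Macaulay}
\newcommand{\ux}{\underline{x}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Ker}{\operatorname{Ker}}
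\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}

\title[Arbitrarily far from Cohen-Macaulay]{Local rings over which every module is arbitrarily far from Cohen-Macaulay}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The multiplicity of a parameter ideal on a module is at most its colength, with equality for maximal \CM\ modules. Bhatt, Hochster and Ma showed that over an F-finite local ring the ratio of the two numbers can be brought arbitrarily close to $1$. We prove that in characteristic zero no positive lower bound survives. For every $d\geq 3$ and $\delta>0$ there is a $d$-dimensional normal isolated singularity over $\C$, with a system of parameters, for which the ratio is at most $\delta$ on every finitely generated module. The same bound holds for complexes, in each homological degree. It holds over a module-finite extension of any given complete local domain of equal characteristic zero and dimension at least three, or of mixed characteristic and dimension at least four. The proof rests on an inequality for modules of finite length, which can be applied at many scales at once. This inequality also gives the sharp numerical obstruction to small \CM\ modules over completed cones.
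\end{abstract}

\subjclass[2020]{Primary 13C14, 13H15; Secondary 13D22, 14J60}

\maketitle

\section{Introduction}\label{intro}

All rings are commutative and Noetherian. The results are stated in \S\ref{summary} and the notation is fixed in \S\ref{notation}. Earlier work is reviewed in \S\ref{history}, and the method is explained in \S\ref{method}.

\subsection{Executive summary}\label{summary}
Hochster's small \CM\ conjecture asked for a finitely generated module on which the colength of a parameter ideal equals its multiplicity. Bhatt, Hochster and Ma \cite{BHM} observed that for many purposes approximate equality is enough. The following invariant measures how good an approximation a ring allows.

\begin{definition}
For a system of parameters $\ux$ of a local ring $R$, put
\[
\theta(\ux;R)=\sup_{M}\ \frac{e(\ux;M)}{\ell(M/\ux M)},
\]
where $M$ runs over the nonzero finitely generated $R$-modules.
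\end{definition}

One always has $0<\theta\leq 1$, and $\theta=1$ if $R$ has a small \CM\ module. By \cite[Proposition 4.14]{BHM}, $\theta=1$ exactly when $R$ has a weakly lim \CM\ sequence. In particular $\theta=1$ for every F-finite local ring of characteristic $p>0$ \cite[Theorem 5.4]{BHM}.

Small \CM\ modules and lim \CM\ sequences are now known not to exist in general in characteristic zero. One could still hope that $\theta=1$ always, or at least that $\theta$ is bounded below in terms of the dimension. Our main result shows that there is no such bound, even in dimension three and even if complexes are allowed in place of modules.

\begin{theorem*}[\bf\ref{main}]
Let $d\geq 3$ and $\delta>0$. There is a complete normal local domain $S$ of dimension $d$, with coefficient field $\C$ and an isolated singularity, and a system of parameters $\ux$ of $S$, such that
\[
e(\ux;M)\ \leq\ \delta\,\ell(M/\ux M)
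\]
for every finitely generated $S$-module $M$. More generally, every bounded complex $C$ of finitely generated $S$-modules satisfies
\[
e\bigl(\ux;H_i(C)\bigr)\leq\delta\,\ell\bigl(H_i(\ux;C)\bigr)\quad\text{for all } i.
\]
\end{theorem*}

The multiplicity of $S$ can be taken polynomial in $1/\delta$. In \S\ref{general} we show that this behavior occurs over every ring of large enough dimension.

\begin{theorem*}[\bf\ref{ext}]
Let $R$ be a complete local domain of dimension $d$ with a system of parameters $\ux$. Assume either that $R\supseteq\Q$ and $d\geq3$, or that $R$ has mixed characteristic $p$, that $d\geq 4$, and that $p$ is one of the parameters. Then for every $\delta>0$ the two inequalities above hold over some normal domain $S$ module-finite over $R$.
\end{theorem*}

Thus, as $S$ increases through the module-finite extension domains of such a ring $R$, the number $\theta(\ux;S)$ decreases to $0$. For F-finite rings it is constantly $1$.

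Both theorems come from an inequality between the numbers of generators and relations of a module, proved in \S\ref{relations}. That inequality also determines the exact numerical threshold for cones.

\begin{theorem*}[\bf\ref{threshold}]
Let $X$ be a smooth complex projective variety of dimension $m\geq2$, and let $L$ be an ample, globally generated line bundle such that
\[
\bigl(K_X^2-2c_2(X)\bigr)\cdot L^{m-2}>(m+1)L^m.
\]
Then $\theta<1$ for every system of parameters of the completed section ring of $(X,L)$. This ring therefore has no weakly lim \CM\ sequence, no lim \CM\ sequence and no small \CM\ module.
\end{theorem*}

The pair $(\PP^m,\cO(1))$ gives equality and has a regular section ring, so the hypothesis cannot be relaxed to $\geq$.

\subsection{Terminology and notation}\label{notation}
Let $\ux=x_1,\dots,x_d$ be a system of parameters of a local ring $R$. We write $\ell$ for length and $e(\ux;M)$ for the multiplicity, taken to be $0$ when $\dim M<d$. We abbreviate $x_1^q,\dots,x_d^q$ to $\ux^{q}$.

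A \emph{complex} is a bounded complex of finitely generated modules. Its Koszul homology $H_i(\ux;C)$ is the homology of its tensor product with the Koszul complex, and $h_i(\ux;C)$ is the length of $H_i(\ux;C)$. A module $M$ is a complex in degree $0$, and $h_0(\ux;M)=\ell(M/\ux M)$.

Suppose that $R$ is module-finite over a regular local ring $A$ with the same residue field, and that $\ux$ is a regular system of parameters of $A$. Then $h_i(\ux;C)$ is the rank of the $i$th term of a minimal free complex over $A$ quasi-isomorphic to $C$, and $e(\ux;M)=\rank_AM$. Since $H_i(C)$ is a subquotient of that term, $e(\ux;H_i(C))\leq h_i(\ux;C)$. Applying this over $k[[\ux^q]]$ when $A=k[[\ux]]$ gives
\begin{equation}\label{lower}
q^d\,e\bigl(\ux;H_i(C)\bigr)\leq h_i(\ux^q;C)\qquad(q\geq1).
\end{equation}

\subsection{Small Cohen-Macaulay modules and their substitutes}\label{history}
Lim \CM\ sequences and their weak variant are developed in \cite{BHM,Ho17,Ma23}. Weakly lim \CM\ sequences suffice for the applications in \cite{HS}.

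The obstruction in characteristic zero is Bogomolov's inequality. For a surface $X$ let $\sigma=K_X^2-8\chi(\cO_X)$ be its signature. Following an observation of Beauville, Anghel showed that $\sigma>L^2$ excludes Ulrich bundles, and he found such surfaces \cite{An1}. He then showed that the same condition excludes graded maximal \CM\ modules \cite{An2}. The inequality of Theorem~\ref{threshold} appears in higher dimension in \cite{Lo} for Ulrich bundles and in \cite{An2} for graded modules.

For arbitrary modules over the completion, stronger hypotheses were needed. Chen \cite{Ch} treated $\sigma>L^2$ with $K_X\equiv4L$, and OpenAI \cite{OAI} treated $\sigma>2L^2$. Anghel \cite{An3} extended the latter result to all dimensions, with $m+4$ in place of $m+1$. Anghel and Chindea \cite{AC} excluded lim \CM\ sequences under $\sigma>L^2$ together with an upper bound on $K_X\cdot L$. They also discuss an earlier conditional claim of this kind, and they leave open the weak forms of the existence conjecture \cite[Conjectures 10.1 and 13.1]{Ho17}.

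These local results bound $H^2_\m(M)$ or the higher Koszul homology from below. They do not bound $\theta$ away from $1$, because the higher Koszul homology can cancel in the alternating sum.

\subsection{The method}\label{method}
We show that there are $t$ and $\eta>0$ such that, over a suitable cone $R$,
\begin{equation}\label{onestep}
\ell(N/\ux^tN)\leq(1-\eta)\,t^d\,\ell(N/\ux N)
\end{equation}
for \emph{every} finitely generated module $N$, including those of finite length. So a fixed proportion is lost between the scales $1$ and $t$. We then construct a ring $S$ containing $n$ copies of $R$, the $j$th of which has $\ux^{t^j}$ as its parameters. The losses multiply, and \eqref{lower} gives $\theta(\ux;S)\leq(1-\eta)^n$. A bound on $\theta(\ux;R)$ alone could not be iterated in this way.

To prove \eqref{onestep} we pull $N$ back to the blow-up, as in \cite{Ch,OAI}. Those papers extend a reflexive module across the exceptional divisor and normalize the extension by elementary modifications, in the manner of Chen and Sun \cite{CS}. This is not available for a module of finite length. Instead we take the Harder-Narasimhan filtration of a thick infinitesimal neighborhood all at once. Bogomolov's inequality contributes an amount proportional to the thickness, while the errors are confined to two boundary layers of bounded width. The ideas of pushing forward to $\PP^2$ and of comparing Harder-Narasimhan polygons there are due to Anghel \cite{An2}.

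We prove nothing about small \CM\ modules in characteristic $p$, or about rings of mixed characteristic and dimension three.

\section{Slopes on a finite cover of the plane}\label{slopes}

In this section $k$ is an algebraically closed field of characteristic zero, $X$ is a smooth connected projective surface over $k$, and $f\colon X\to P=\PP^2_k$ is a finite morphism. We put $L=f^*\cO_P(1)$ and $\sigma=K_X^2-8\chi(\cO_X)$, and we assume that
\[
\gamma:=\frac{\sigma-L^2}{8L^2}>0 .
\]
We fix $a\geq1$ such that $f_*L^a$ is globally generated. This gives a surjection $\cO_P(-a)^b\to f_*\cO_X$. All sheaves are coherent.

\begin{notation}
For a sheaf $G$ on $X$, the symbols $\rk G$, $\deg G$ and $\ch_2G$ denote the invariants of $f_*G$ on $P$. On either surface, the slope of a torsion-free sheaf is $\mu=\deg/\rk$. On $X$ this is an increasing affine function of the usual $L$-slope, as the next proof shows. It therefore defines the usual notion of slope semistability, and $\mu(G\otimes L)=\mu(G)+1$.
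\end{notation}

The following computation is essentially \cite[Proposition 2.6]{An2}.

\begin{lemma}\label{bog}
Let $G$ be a semistable torsion-free sheaf of slope $\mu$. If $G$ is a sheaf on $P$, then $\ch_2G\leq\frac12\mu^2\rk G$. If $G$ is a sheaf on $X$, then $\ch_2G\leq(\frac12\mu^2-\gamma)\rk G$.
\end{lemma}

\begin{proof}
Bogomolov's inequality \cite[Theorem 3.4.1]{HL} says that a semistable torsion-free sheaf of rank $n$ on a smooth projective surface in characteristic zero has $\Delta=2nc_2-(n-1)c_1^2\geq0$. On $P$ this is the first assertion.

Let $G$ have rank $n$ on $X$, so that $\rk G=nL^2$. Put $\beta=c_1(G)/n-K_X/2$. Riemann-Roch on $X$ and on $P$ gives two expressions for $\chi(G\otimes L^j)$:
\[
n\Bigl(\frac{(\beta+jL)^2}{2}-\frac\sigma8-\frac{\Delta}{2n^2}\Bigr)
=\rk G\Bigl(\frac{(\mu+j+\frac32)^2}{2}-\frac18\Bigr)+\ch_2G-\frac{\mu^2}{2}\rk G .
\]
The coefficients of $j$ give $\beta\cdot L=(\mu+\frac32)L^2$. Hence $\beta^2\leq(\mu+\frac32)^2L^2$ by the Hodge index theorem. Setting $j=0$ and using $\Delta\geq0$, we get $\ch_2G-\frac12\mu^2\rk G\leq\frac18\rk G-\frac18n\sigma=-\gamma\rk G$.
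\end{proof}

\begin{discussion}\label{HN}
{\bf Harder-Narasimhan functions.} Let $G$ be a sheaf on $P$ or on $X$. Suppose that the Harder-Narasimhan factors of $G$ modulo torsion have slopes $\mu_i$ and that their values of $\rk$ are $\rho_i$. For real $u$, let $G^{\geq u}$ be the step of the filtration that consists of the torsion and the factors with $\mu_i\geq u$. Any homomorphism $G\to G'$ maps $G^{\geq u}$ into $G'^{\geq u}$.

We say that $G$ \emph{has slopes $\geq u$} if $G=G^{\geq u}$. This condition passes to quotients and extensions. We say that $G$ \emph{has slopes $<u$} if $G^{\geq u}=0$. This condition includes torsion-freeness, and it passes to subsheaves and extensions.

Put $\lambda_u(G)=u\rk G-\deg G$, which is additive in exact sequences, and put
\[
\Psi_G(u)=\sum_i\rho_i\max(u-\mu_i,0),\qquad \Phi_G(u)=\sum_i\rho_i\max(\mu_i-u,0).
\]
Then $\Psi_G(u)$ is the maximum of $\lambda_u$ over the quotients of $G$. If $G$ is torsion-free, then $\Phi_G(u)=\Psi_G(u)-\lambda_u(G)$, and this is the maximum of $-\lambda_u$ over the subsheaves of $G$. The following facts are immediate.
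\begin{enumerate}[label=(\alph*)]
\item If $G'\to G\to G''\to0$ is exact, then $\Psi_{G''}\leq\Psi_G\leq\Psi_{G'}+\Psi_{G''}$.
\item If $G$ has slopes $\geq u_0$, then $\Psi_G(u)\leq\max(u-u_0,0)\rk G$.
\item If $G$ has slopes $<u$, then $\Psi_G(u)=\lambda_u(G)\geq0$.
\end{enumerate}
For a sheaf $G$ on $X$, we write $\Psi^X_G$ and $\Phi^X_G$ for the functions computed on $X$, and $\Psi_G$ for the function of $f_*G$. Every quotient on $X$ gives a quotient on $P$, so $\Psi^X_G\leq\Psi_G$.
\end{discussion}

\begin{lemma}\label{shift}
Let $G$ be a sheaf on $X$. If $G$ has slopes $\geq u$, then $f_*G$ has slopes $\geq u-a$. If $G$ has slopes $<u$, then $f_*G$ has slopes $<u+a$.
\end{lemma}

\begin{proof}
Suppose that $f_*G$ has a nonzero semistable torsion-free quotient $F$ of slope $<u-a$. Adjunction gives a nonzero $\cO_X$-linear map $G\to\mathcal{H}om_P(f_*\cO_X,F)\subseteq F(a)^b$. Its image is a torsion-free quotient of $G$ of slope $<u$. This proves the first statement.

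For the second, suppose that $G$ is torsion-free and that $F\subseteq f_*G$ is nonzero and semistable of slope $\geq u+a$. The $\cO_X$-submodule generated by $F$ is a quotient of $F(-a)^b$, so it has slope $\geq u$.
\end{proof}

\begin{proposition}\label{integral}
Let $\cW$ be a direct sum of line bundles on $P$, let $\cQ$ be a torsion-free sheaf on $X$, and let $0\to\cS\to\cW\to f_*\cQ\to0$ be exact. Put $\Theta=\Psi_\cS+\Psi^X_\cQ-\Psi_\cW$. Then
\[
\Theta\leq\Psi_\cS,\qquad\Theta\leq\Phi^X_\cQ,\qquad\text{and}\qquad\gamma\rk\cQ\leq\int_{-\infty}^\infty\Theta(u)\,du .
\]
\end{proposition}

\begin{proof}
The first inequality holds because $\Psi^X_\cQ\leq\Psi_\cQ\leq\Psi_\cW$. Since $\lambda_u$ is additive, we also have $\Theta=\Phi_\cS+\Phi^X_\cQ-\Phi_\cW$. The second inequality follows because $\Phi_\cS\leq\Phi_\cW$. These two expressions also show that $\Theta(u)=0$ for $|u|\gg0$.

If $G$ is torsion-free and $w$ exceeds all its slopes, then
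\[
\int_{-\infty}^w\Psi_G(u)\,du=\frac{w^2}2\rk G-w\deg G+\frac12\sum_i\rho_i\mu_i^2 .
\]
Apply this to $\cS$, to $\cQ$ on $X$, and to $\cW$. The terms involving $w$ cancel. By Lemma~\ref{bog}, the last term is at least $\ch_2\cS$ for $\cS$ and at least $\ch_2\cQ+\gamma\rk\cQ$ for $\cQ$. For $\cW$ it equals $\ch_2\cW=\ch_2\cS+\ch_2\cQ$.
\end{proof}

\section{Sheaves on the blow-up}\label{blowup}

We keep the hypotheses of \S\ref{slopes}. Let $A=k[x,y,z]$ be the homogeneous coordinate ring of $P$, and let $\m=(x,y,z)$. Let $R$ be a module-finite graded $A$-algebra with a graded $A$-algebra map $R\to\bigoplus_{j\geq0}H^0(X,L^j)$ that is bijective in large degrees. We take $a$ so large that $R_a\to H^0(X,L^a)$ is bijective.

\begin{notation}
Let $Z=\Spec_P\bigl(\bigoplus_{j\geq0}\cO_P(j)\bigr)$ be the blow-up of $\Spec A$ at $\m$, and write $\cO=\cO_Z$. Let $E$ be the exceptional divisor and $\cI=\m\cO$ its ideal sheaf. We put $\cO(j)=\cI^j$ for every integer $j$. This sheaf is the pullback of $\cO_P(j)$, and $\cO(1)$ is ample.

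Let $\cB$ be the pullback of $f_*\cO_X$ to $Z$. It is the finite $\cO$-algebra whose spectrum is $\Spec_X\bigl(\bigoplus_{j\geq0}L^j\bigr)$. The natural map $R\otimes_A\cO\to\cB$ is an isomorphism outside $E$.

Let $V$ be the local ring of $Z$ at the generic point of $E$, and let $\tau$ be a uniformizer of $V$. We write $\cF_V$ for the stalk of a sheaf $\cF$ at that point.
\end{notation}

\begin{discussion}\label{support}
An $\cO$-module $\cF$ supported on $E$ is the same thing as a sheaf $F$ on $P$ together with a nilpotent map $F(1)\to F$. The sheaf $F$ is the direct image of $\cF$ under $Z\to P$, and the image of the map is $\cI\cF$. We do not distinguish $\cF$ from $F$. Note that $\rk\cF$ is the length of the $V$-module $\cF_V$. In the same way, a $\cB$-module supported on $E$ is a sheaf $G$ on $X$ together with a nilpotent map $G\otimes L\to G$.

The map $F(1)\to F$ sends $F^{\geq u}(1)$ into $F^{\geq u+1}$. So $F^{\geq u}$ is an $\cO$-submodule, and likewise $G^{\geq u}$ is a $\cB$-submodule. We shall use the following two facts.
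\begin{enumerate}[label=(\alph*)]
\item A quotient of $\cO(j)^n$ that is supported on $E$ has slopes $\geq j$. Indeed, on $P$ it is a quotient of a finite sum of sheaves $\cO_P(j')$ with $j'\geq j$.
\item Suppose that $\cF$ has slopes $\geq u$ and $<u+l$, where $l$ is a positive integer. Then $\cI^l\cF=0$. If $\cF_V$ is generated by $g$ elements, it follows that $\rk\cF\leq lg$. The same holds for a $\cB$-module whose slopes on $X$ lie in this range.
\end{enumerate}
\end{discussion}

\begin{discussion}\label{constants}
{\bf Three constants.} Let $\varphi_1,\dots,\varphi_b$ be a basis of $R_a$. These elements are sections of $\cI^a\cB$, and they generate it over $\cO$ because $f_*L^a$ is globally generated. We obtain a surjection $\cO(-a)^b\to\cB$. Its restriction to $\cO^b\subseteq\cO(-a)^b$ sends the $i$th basis vector to $\varphi_i$.

Let $\cJ$ be the kernel of this surjection. Fix an integer $c\geq a$ such that $\cJ$ is a quotient of a finite sum of copies of $\cO(-c)$.

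The map $\iota\colon R\otimes_AV\to\cB_V$ has kernel and cokernel killed by some power $\tau^h$. Send $w\in\cB_V$ to $\tau^hw'$, where $\iota(w')=\tau^hw$. This defines an $(R\otimes_AV)$-linear map $\psi$ with $\psi\iota=\tau^{2h}$. Put $c'=2h$. Then for every $R$-module $N$,
\begin{equation}\label{kernel}
\tau^{c'}\ \text{kills the kernel of}\ \ N\otimes_AV\to N\otimes_R\cB_V .
\end{equation}
The integers $b$, $c$ and $c'$ depend only on $R$, $f$ and $a$.
\end{discussion}

\section{Generators and relations}\label{relations}

The next theorem is the main step of the paper. It says that an $R$-module with $r$ generators over $A$ has at least $\varepsilon r$ relations, and that these are already visible modulo a fixed power of $\m$.

\begin{theorem}\label{key}
In the setting of \S\ref{blowup} there are an integer $t\geq 1$ and a real number $\varepsilon>0$ with the following property. Let $N$ be an $R$-module, and let $A^r\to N$ be an $A$-linear surjection. Suppose that its kernel lies in $K_0+\m^tA^r$, where $K_0\subseteq A^r$ is generated by $s$ elements. Then $s\geq\varepsilon r$.
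\end{theorem}

\begin{proof}
Put $C_1=(1+b)\bigl((a+c)^3+a^3\bigr)$. Choose an integer $v\geq2a$ such that
\begin{equation}\label{choice}
\frac{\gamma(v-a)^2}{2v}\geq C_1+1 .
\end{equation}
We shall prove the theorem with
\[
t=v+a+c',\qquad\varepsilon=\frac1{(v+c)(v^2+\gamma)} .
\]
Let $n_1,\dots,n_r\in N$ be the images of the basis of $A^r$. Put $\cM=N\otimes_R\cB$ and $\cG=\cM/\cI^v\cM$. Then $\cG$ is a $\cB$-module supported on $E$, and hence a sheaf on $X$.

\medskip\noindent\emph{Step 1: covering $\cG$ by a sum of line bundles.}
The elements $n_j$ give a map $\cO^r\to\cM$, and also a surjection $\cO(-a)^{br}\to\cB^r\to\cM$. Write each product $\varphi_in_j$ as an $A$-linear combination of $n_1,\dots,n_r$. The coefficients define a map $\cO^{br}\to\cO^r$, and the two resulting maps $\cO^{br}\to\cM$ agree. Let $\wt\cW$ be the pushout of
\[
\cO^r\longleftarrow\cO^{br}\hookrightarrow\cO(-a)^{br}.
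\]
We obtain a surjection $\pi\colon\wt\cW\to\cM$ and an exact sequence
\[
0\to\cO^r\to\wt\cW\to\cT\to0,\qquad\cT=\bigl(\cO(-a)/\cO\bigr)^{br}.
\]
In particular $\cI^a\wt\cW\subseteq\cO^r$.

Put $\cD=(\cO/\cI^v)^r$ and $\cW=\wt\cW/\cI^v\cO^r$. Then $\pi$ induces a surjection $\cW\to\cG$, and $\cW$ is an extension of $\cT$ by $\cD$. As sheaves on $P$ we have
\[
\cT=\bigoplus_{-a\leq j<0}\cO_P(j)^{br},\qquad\cD=\bigoplus_{0\leq j<v}\cO_P(j)^r .
\]
Line bundles on $P$ have no $H^1$, so $\cW\cong\cT\oplus\cD$ as sheaves on $P$. Therefore
\begin{equation}\label{PsiW}
\Psi_\cW(u)=\lambda_u(\cT)+\Psi_\cD(u)\qquad(u\geq0).
\end{equation}
Since $V$ is a discrete valuation ring, every subquotient of $\cW_V$ is generated by $(1+b)r$ elements.

We claim that $\cS_0=\Ker(\cW\to\cG)$ has slopes $\geq-c$. It is a quotient of the kernel of $\cO^r\oplus\cO(-a)^{br}\to\cG$. That kernel has a filtration with factors $\cJ^r$, $\Ker(\cB^r\to\cG)$ and $\cO^r$. The middle factor is generated over $\cB$ by $\cI^v\cB^r$ and by the relations of $N$ over $R$. So it is a quotient of a finite sum of copies of $\cO(-a)$ and $\cO(v-a)$. The claim now follows from Discussion~\ref{support}(a).

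\medskip\noindent\emph{Step 2: choosing a torsion-free quotient.}
Let $\cZ\subseteq\wt\cW$ be the subsheaf of sections killed by a power of $\cI$. It meets $\cO^r$ in zero. Hence $\cI^a\cZ=0$, and $\cZ$ embeds both in $\cW$ and in $\cT$. We also have
\[
\cO^r\subseteq\wt\cW/\cZ\subseteq\cO(-a)^r,
\]
so that $\cT/\cZ\subseteq(\cO(-a)/\cO)^r$. Thus both $\cZ$ and $\cT/\cZ$ have slopes $<0$.

Let $\wt\cU\subseteq\cM$ be the $\cB$-submodule generated by $\pi(\cZ)$. It is killed by $\cI^a$. Let $\cU$ be its image in $\cG$. Using Harder-Narasimhan filtrations \emph{on $X$}, define the $\cB$-modules
\[
\cH=\cU^{\geq0},\qquad\cG_1=\cG/\cH,\qquad\cQ=\cG_1/\cG_1^{\geq v}.
\]
The sheaf $\cQ$ is torsion-free on $X$ and has slopes $<v$ there.

Let $\cS_1\subseteq\cS$ be the kernels of $\cW\to\cG_1$ and of $\cW\to\cQ$, respectively. By Lemma~\ref{shift}, the following hold on $P$:
\begin{itemize}
\item $\cS_1/\cS_0=\cH$ has slopes $\geq-a$;
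\item $\cS/\cS_1=\cG_1^{\geq v}$ has slopes $\geq v-a$;
\item $\cU/\cH$ has slopes $<a$.
\end{itemize}
In particular $\cS_1$ and $\cS$ have slopes $\geq-c$. Put $\cZ_1=\cZ\cap\cS_1$. Then $\cZ/\cZ_1$ embeds in $\cU/\cH$, so it has slopes $<a$.

\medskip\noindent\emph{Step 3: using the hypothesis on the relations.}
Put $\cE=\cS_1/\cZ_1$, a subsheaf of $\cW/\cZ$. We claim that
\begin{equation}\label{small}
\Psi_\cE(u)\leq(v+c)\,v\,s\qquad(u\leq v-a).
\end{equation}
The image of $\cI^v\wt\cW$ in $\cW$ lies in $\cS_0$, and it has slopes $\geq v-a$ by Discussion~\ref{support}(a). Let $\cE'$ be the quotient of $\cE$ by the image of this sheaf. For $u\leq v-a$ we have $\Psi_\cE(u)\leq\Psi_{\cE'}(u)$. Since $\cE'$ has slopes $\geq-c$, it suffices to prove that $\rk\cE'\leq vs$.

Put $\Lambda=(\wt\cW/\cZ)_V$, so that $V^r\subseteq\Lambda\subseteq\tau^{-a}V^r$. Then $\cE'_V$ is a submodule of $\Lambda/\tau^v\Lambda$. The preimage of $\cS_1$ in $\wt\cW$ lies in $\pi^{-1}(\wt\cU)+\cI^v\wt\cW$. So every element of $\cE'_V$ is represented by some $\xi\in\wt\cW_V$ with $\pi(\xi)\in\wt\cU_V$.

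For such a $\xi$, the element $\tau^a\xi$ lies in $V^r$ and maps to zero in $\cM_V$. By \eqref{kernel}, $\tau^{a+c'}\xi$ maps to zero in $N\otimes_AV$. Hence
\[
\tau^{a+c'}\xi\in K_0V+\tau^tV^r .
\]
Let $\Sigma$ be the intersection of $\Lambda$ with the span of $K_0$ over $V[1/\tau]$. It is a free $V$-module of rank at most $s$. Since $t-a-c'=v$, the image of $\xi$ in $\Lambda$ lies in $\Sigma+\tau^vV^r$. So $\cE'_V$ is a subquotient of $\Sigma/\tau^v\Sigma$, and its length is at most $vs$. This proves \eqref{small}.

\medskip\noindent\emph{Step 4: bounding $\Theta$.}
Let $\Theta$ be the function of Proposition~\ref{integral} for the sequence $0\to\cS\to\cW\to f_*\cQ\to0$. For $u\leq-c$ we have $\Theta(u)\leq\Psi_\cS(u)=0$. For $u\geq v$ we have $\Theta(u)\leq\Phi^X_\cQ(u)=0$. Three ranges remain.

Suppose that $-c\leq u\leq a$. By Discussion~\ref{support}(b), the rank of $\cS/\cS^{\geq a}$ is at most $(a+c)(1+b)r$. Hence
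\[
\Theta(u)\leq\Psi_\cS(u)\leq(a+c)^2(1+b)r .
\]

Suppose that $v-a\leq u\leq v$. In the same way, the rank of $\cQ^{\geq v-a}$ is at most $a(1+b)r$. Hence
\[
\Theta(u)\leq\Phi^X_\cQ(u)\leq a^2(1+b)r .
\]
Together these two ranges contribute at most $C_1r$ to $\int\Theta$.

Finally, suppose that $a\leq u\leq v-a$. The sheaves $\cZ_1$, $\cZ/\cZ_1$ and $\cT/\cZ$ all have slopes $<u$. The sheaf $\cG_1$ is an extension of a quotient of $\cW/\cZ$ by $\cZ/\cZ_1$, and $\cW/\cZ$ is an extension of $\cT/\cZ$ by $\cD$. Discussion~\ref{HN} therefore gives
\begin{align}
\Psi_{\cS_1}(u)&\leq\lambda_u(\cZ_1)+\Psi_\cE(u),\label{first}\\
\Psi_{\cG_1}(u)&\leq\lambda_u(\cZ/\cZ_1)+\lambda_u(\cT/\cZ)+\Psi_\cD(u).\notag
\end{align}
Adding these and using \eqref{PsiW}, we get $\Psi_{\cS_1}(u)+\Psi_{\cG_1}(u)\leq\Psi_\cW(u)+\Psi_\cE(u)$.

Now $\Psi^X_\cQ\leq\Psi_{\cG_1}$. Also $\Psi_\cS(u)\leq\Psi_{\cS_1}(u)$, because $\cS/\cS_1$ has slopes $\geq v-a$. Thus $\Theta(u)\leq\Psi_\cE(u)$ in this range. By Proposition~\ref{integral} and \eqref{small},
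\begin{equation}\label{upper}
\gamma\rk\cQ\leq C_1r+(v+c)v^2s .
\end{equation}

\medskip\noindent\emph{Step 5: bounding $\rk\cQ$ from below.}
Take $u=v-a$. Since $\cG_1^{\geq v}$ has slopes $\geq u$ on $P$, we have
\[
\Psi_\cQ(u)=\Psi_{\cG_1}(u)\geq\Psi_\cW(u)-\Psi_{\cS_1}(u).
\]
We also have $\lambda_u(\cT)-\lambda_u(\cZ_1)=\lambda_u(\cZ/\cZ_1)+\lambda_u(\cT/\cZ)\geq0$. So \eqref{PsiW}, \eqref{first} and \eqref{small} give
\[
\Psi_\cQ(u)\geq\Psi_\cD(u)-\Psi_\cE(u)\geq\frac{(v-a)^2}{2}\,r-(v+c)vs .
\]
On the other hand, $f_*\cQ$ is a quotient of $\cW$, so it has slopes $\geq-a$. Hence $\Psi_\cQ(u)\leq v\rk\cQ$. Combining this with \eqref{upper}, we obtain
\[
\frac{\gamma(v-a)^2}{2v}\,r\leq C_1r+(v+c)(v^2+\gamma)s .
\]
By \eqref{choice}, this gives $r\leq(v+c)(v^2+\gamma)s$.
\end{proof}

We now pass to arbitrary dimension and to Koszul homology.

\begin{definition}
Let $X$ be a smooth connected projective variety over $k$ of dimension $m\geq2$, and let $L$ be an ample, globally generated line bundle on $X$. We call the pair $(X,L)$ \emph{obstructed} if
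\[
\bigl(K_X^2-2c_2(X)\bigr)\cdot L^{m-2}>(m+1)L^m .
\]
\end{definition}

For a surface, Noether's formula gives $K_X^2-2c_2(X)=3\sigma$. So a polarized surface is obstructed exactly when $\gamma>0$.

\begin{proposition}\label{koszul}
Let $(X,L)$ be obstructed of dimension $m$, and put $d=m+1$. Let $W\subseteq H^0(X,L)$ be a base point free subspace of dimension $d$. Let $\wh R$ be the completion of $R=\bigoplus_{j\geq0}H^0(X,L^j)$ at its vertex. Then there are an integer $t\geq1$ and a real number $0<\eta<1$ such that
\[
h_i(\ux^t;C)\leq(1-\eta)\,t^d\,h_i(\ux;C)
\]
for every basis $\ux$ of $W$, every complex $C$ over $\wh R$, and every $i$.
\end{proposition}

\begin{proof}
Let $A$ be the symmetric algebra of $W$, and let $\m=WA$. We first show that the conclusion of Theorem~\ref{key} holds for $A\subseteq R$.

Choose $m-2$ general elements of $W$. By Bertini's theorem and the ampleness of $L$, they cut out a smooth connected surface $X'\subseteq X$. The class $K_X^2-2c_2(X)$ is twice the degree two part of the Chern character of the tangent bundle. Passing to a smooth member of $|L|$ therefore subtracts $L^2$ from this class. It follows that
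\[
\bigl(K_X^2-2c_2(X)\bigr)\cdot L^{m-2}-(m+1)L^m
\]
is unchanged at each step, and so $(X',L|_{X'})$ is obstructed.

Let $A'$ and $R'$ be the quotients of $A$ and $R$ by the chosen elements. They satisfy the hypotheses of \S\ref{blowup} for $X'$. Let $t$ and $\varepsilon$ be the constants of Theorem~\ref{key} for $R'$. Any surjection $A^r\to N$ as in that theorem reduces to a surjection $A'^r\to N\otimes_AA'$ with the same $r$ and $s$. So $t$ and $\varepsilon$ work for $R$ as well. They do not depend on a basis of $W$.

Now let $\ux$, $C$ and $i$ be given. Let $F$ be a minimal free complex over $\wh A$ quasi-isomorphic to $C$, and put $\beta=\rank F_i=h_i(\ux;C)$. Let $B=A/(\ux^t)$, which has length $t^d$. The $R$-module $N=H_i(\ux^t;C)$ is isomorphic over $A$ to $H_i(F\otimes B)$. Define
\[
\lambda=t^d\beta-\ell(N)\geq0 .
\]

The module of cycles $U\subseteq F_i\otimes B=B^\beta$ has colength at most $\lambda$. Its image in $k^\beta$ therefore has dimension $r_0\geq\beta-\lambda$. Lifting a basis of this image and extending it to a basis of $B^\beta$, we get $U=B^{r_0}\oplus U'$ with $U'\subseteq B^{\beta-r_0}$. In particular $\ell(U')\leq t^d\lambda$.

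Hence there is a surjection $B^r\to N$ with $r=r_0+\ell(U')$, and $\beta-\lambda\leq r\leq\beta+t^d\lambda$. Its kernel has length
\[
t^dr-\ell(N)\leq(t^{2d}+1)\lambda,
\]
so it is generated by at most that many elements. Since $(\ux^t)\subseteq\m^t$, the first part of the proof gives $(t^{2d}+1)\lambda\geq\varepsilon(\beta-\lambda)$. We may take $\eta=\varepsilon\,t^{-d}(t^{2d}+1+\varepsilon)^{-1}$.
\end{proof}

\begin{theorem}\label{threshold}
Let $(X,L)$ be obstructed, and let $\wh R$ be its completed section ring. Then $\theta(\ux;\wh R)<1$ for every system of parameters $\ux$. In particular, $\wh R$ has no weakly lim \CM\ sequence, no lim \CM\ sequence and no small \CM\ module.
\end{theorem}

\begin{proof}
If $\ux$ is a basis of a subspace $W$ as in Proposition~\ref{koszul}, then that proposition and \eqref{lower} give $\theta(\ux;\wh R)\leq1-\eta$. By \cite[Proposition 4.14]{BHM}, a sequence $\{M_n\}_n$ is weakly lim \CM\ if and only if $e(\ux;M_n)/\ell(M_n/\ux M_n)\to1$ for one, or equivalently every, system of parameters. So no such sequence exists, and $\theta<1$ for every $\ux$. A lim \CM\ sequence is weakly lim \CM, and so is the constant sequence on a small \CM\ module.
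\end{proof}

\begin{example}\label{exist}
Obstructed pairs exist in every dimension $m\geq2$. Anghel \cite{An1} (see also \cite[\S4]{An3}) proves the following. For each $n\geq3$, the Hirzebruch surface $Y_n$ attached to the Hesse arrangement has a very ample line bundle $H_n$ with
\[
H_n^2=7n^9,\qquad\sigma(Y_n)=(3n^2-11)n^9 .
\]
As in \cite[\S5]{An2}, take $X=Y_n\times\PP^{m-2}$ and $L=H_n\boxtimes\cO(1)$. Then
\begin{align*}
\bigl(K_X^2-2c_2(X)\bigr)\cdot L^{m-2}&=3\sigma(Y_n)+(m-1)\tbinom{m-2}{2}H_n^2,\\
L^m&=\tbinom m2H_n^2 .
\end{align*}
So $(X,L)$ is obstructed exactly when $\sigma(Y_n)>(m-1)^2H_n^2$, which holds for large $n$. By the Lefschetz principle, obstructed pairs exist over every algebraically closed field of characteristic zero.
\end{example}

\section{Losses at many scales}\label{scales}

In this section $k$ is again an algebraically closed field of characteristic zero. We prove the main theorem.

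\begin{theorem}\label{main}
Let $d\geq3$ and $\delta>0$. There is a smooth connected projective variety $Y$ over $k$, with a finite morphism $Y\to\PP^{d-1}$, that has the following property. Let $\ux=x_1,\dots,x_d$ be the homogeneous coordinates, and let $S$ be the completion of $\bigoplus_{j\geq0}H^0(Y,\cO_Y(j))$ at its vertex. Then $S$ is a complete normal local domain of dimension $d$ with an isolated singularity, and:
\begin{enumerate}[label=(\alph*)]
\item There is an integer $q$ such that $h_i(\ux^q;C)\leq\delta\,q^d\,h_i(\ux;C)$ for every complex $C$ over $S$ and every $i$.
\item For every such $C$ and $i$, we have $e\bigl(\ux;H_i(C)\bigr)\leq\delta\,h_i(\ux;C)$. In particular $\theta(\ux;S)\leq\delta$.
\end{enumerate}
Moreover, there is a constant $\kappa$, independent of $\delta$, such that for $\delta\leq\frac12$ one can arrange that $e(\ux;S)\leq\delta^{-\kappa}$.
\end{theorem}

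\begin{proof}
By Example~\ref{exist} there is an obstructed pair $(X,L)$ of dimension $m=d-1$. Fix $W$, $R$, $t$ and $\eta$ as in Proposition~\ref{koszul}. Let $n$ be the least positive integer with $(1-\eta)^n\leq\delta$.

For $q\geq1$, let $\phi_q\colon\PP^m\to\PP^m$ be the morphism given by $\ux^q$. We construct a tower of smooth connected varieties and finite surjective morphisms
\[
Y_n\to Y_{n-1}\to\cdots\to Y_0=\PP^m .
\]
Suppose that $Y_j$ has been constructed. Consider the composite
\[
Y_j\longrightarrow\PP^m\xrightarrow{\ \phi_{t^j}\ }\PP^m .
\]
Every basis $\underline w$ of $W$ defines a finite morphism $X\to\PP^m$, and changing the basis translates this morphism by an element of $\mathrm{GL}_d$.

We use Kleiman's theorem \cite{Kl}, \cite[Theorem III.10.8]{Har}. It says that, in characteristic zero, if two smooth varieties map to a homogeneous space, then the fiber product of one with a general translate of the other is empty or smooth of the expected dimension. So for a general basis $\underline w^{(j)}$, the fiber product $Y_j\times_{\PP^m}X$ is smooth of pure dimension $m$. It is finite over $Y_j$ of degree $L^m$. Let $Y_{j+1}$ be one of its connected components.

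Put $Y=Y_n$. Its section ring is a normal graded domain, module-finite over $k[\ux]$ and regular away from the vertex. By excellence, $S$ is a normal local domain with an isolated singularity. Its multiplicity $e(\ux;S)$ is the degree of $Y\to\PP^m$, which is at most $(L^m)^n$. This gives the last assertion of the theorem.

For $0\leq j<n$, the morphism $Y\to Y_{j+1}\to X$ pulls $L$ back to $\cO_Y(t^j)$, and it pulls $\underline w^{(j)}$ back to $\ux^{t^j}$. It therefore induces a module-finite homomorphism $\wh R\to S$ that sends $\underline w^{(j)}$ to $\ux^{t^j}$.

Let $C$ be a complex over $S$, and view it as a complex over $\wh R$ through this homomorphism. Both rings have residue field $k$. Proposition~\ref{koszul}, applied to the basis $\underline w^{(j)}$, gives
\[
h_i\bigl(\ux^{t^{j+1}};C\bigr)\leq(1-\eta)\,t^d\,h_i\bigl(\ux^{t^j};C\bigr)\qquad(0\leq j<n).
\]
Chaining these $n$ inequalities proves (a) with $q=t^n$. Part (b) follows from (a) and \eqref{lower}.
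\end{proof}

\begin{remark}
For a module $N$, part (a) reads
\[
\ell(N/\ux^qN)\leq\delta\,q^d\,\ell(N/\ux N).
\]
If $N$ is an arbitrary module over an arbitrary local ring, the best general bound is $q^d\,\ell(N/\ux N)$. Over an F-finite local ring $R$, the modules $F^n_*R$ attain this bound asymptotically for each $q$, by \cite[Theorem 5.4]{BHM}. So the failure in characteristic zero is already visible on the single Artinian ring $S/\ux^qS$.
\end{remark}

\section{Arbitrary complete local domains}\label{general}

We finish by transferring Theorem~\ref{main} to finite extensions of a given ring, including rings of mixed characteristic.

\begin{theorem}\label{ext}
Let $R$ be a complete local domain of dimension $d$, and let $\ux$ be a system of parameters. Assume one of the following:
\begin{enumerate}[label=(\arabic*)]
\item $R\supseteq\Q$ and $d\geq3$;
\item $R$ has mixed characteristic $p$, $d\geq4$, and $p$ is one of the elements of $\ux$.
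\end{enumerate}
Then for every $\delta>0$ there is a normal domain $S$, module-finite over $R$, such that
\[
e\bigl(\ux;H_i(C)\bigr)\leq\delta\,h_i(\ux;C)
\]
for every complex $C$ over $S$ and every $i$.
\end{theorem}

\begin{proof}
Let $D$ be a coefficient field of $R$ in case (1), and a Cohen ring of $R$ in case (2). Let $\underline y=y_1,\dots,y_n$ be the parameters other than $p$, so that $n\geq3$ in both cases. Then $R$ is module-finite over $A=D[[\underline y]]$, and $\ux$ is a regular system of parameters of $A$. Let $K$ be the fraction field of $D$, and let $k$ be an algebraic closure of $K$.

Apply Theorem~\ref{main} over $k$ in dimension $n$. Let $S_0\supseteq k[\underline y]$ be the resulting graded ring, and let $\wh S_0$ be its completion. There are a finite extension $K'\subseteq k$ of $K$ and a module-finite $K'[\underline y]$-algebra $S_1$ with $S_1\otimes_{K'}k=S_0$. Choose a $D[\underline y]$-subalgebra $S_2\subseteq S_1$, module-finite over $D[\underline y]$, with $S_2\otimes_DK=S_1$. In case (2) this is done by multiplying algebra generators of $S_1$ by a large power of $p$.

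The map $\Spec S_2\to\Spec D[\underline y]$ is finite and surjective. Hence $R\otimes_{D[\underline y]}S_2$ is module-finite over $R$ and has a prime lying over $(0)$. Let $S$ be the normalization of the quotient by such a prime. It is a complete normal local domain, module-finite over $R$.

Let $C$ be a complex over $S$, and let $F$ be a minimal free complex over $A$ quasi-isomorphic to it. Multiplying both sides by the degree of the residue field extension, we see that the inequality to be proved is
\[
\rank_AH_i(C)\leq\delta\rank F_i .
\]

The map $A\to A'=k[[\underline y]]$ is flat, and $C'=C\otimes_AA'$ is a complex of modules over $S_2\otimes_{D[\underline y]}A'$. This ring is a product indexed by the $K$-embeddings $K'\to k$. Each embedding extends to an automorphism of $k$, so each factor is isomorphic to $\wh S_0$ by an isomorphism that fixes $\underline y$. The complex $C'$ decomposes accordingly, and Theorem~\ref{main}(b) applies to each summand. Summing over the factors gives
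\[
\rank_AH_i(C)=\rank_{A'}H_i(C')\leq\delta\,h_i(\underline y;C').
\]
Finally, $C'$ is quasi-isomorphic to the free complex $F\otimes_AA'$, so $h_i(\underline y;C')\leq\rank F_i$.
\end{proof}

\begin{corollary}
Let $R$ be a complete local domain of equal characteristic and dimension $d$, with residue field $K$, and let $\ux$ be a system of parameters. If $K$ has characteristic $p>0$, assume that $[K:K^p]<\infty$. As $S$ runs over the module-finite extension domains of $R$,
\[
\inf_S\ \theta(\ux;S)=
\begin{cases}
0&\text{if }\operatorname{char}K=0\text{ and }d\geq3,\\
1&\text{otherwise.}
\end{cases}
\]
\end{corollary}

\begin{proof}
The first case is Theorem~\ref{ext}. If $d\leq2$, the normalization of $S$ is a small \CM\ module over $S$. In characteristic $p$ the ring $S$ is F-finite, so $\{F^n_*S\}_n$ is a lim \CM\ sequence by \cite[Theorem 5.4]{BHM}.
\end{proof}

\begin{remark}
The rings in Theorem~\ref{main} have multiplicities that grow as $\delta\to0$. We do not know whether $\theta(\ux;R)$ has a positive lower bound that depends only on $\dim R$ and $e(\ux;R)$. By the last assertion of Theorem~\ref{main}, any such bound must decay at least like a negative power of the multiplicity.
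\end{remark}

\end{document}
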